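\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Generic positivity of metric entropy]
{Generic positivity of metric entropy for geodesic flows near the round two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{37D25, 37A35, 37J40, 53C22}
\keywords{Geodesic flow, metric entropy, generic metric, perturbation, Lyapunov exponent}

\begin{document}

\begin{abstract}
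We show that the geodesic flow has positive Liouville entropy for a $C^\infty$ open and dense set of Riemannian metrics near the round metric of $S^2$, and in fact among all strictly $\frac14$-pinched metrics. More generally, every metric on a closed surface with a non-hyperbolic closed geodesic is a $C^\infty$ limit of open sets of metrics with positive entropy. On every closed surface, such open sets are $C^2$ dense. Generically, entropy is produced in arbitrarily thin tubes around every elliptic closed geodesic. We also obtain real-analytic metrics of positive entropy arbitrarily close to the round metric of $S^n$ for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the following question. If one slightly deforms a round sphere in a typical way, does a set of geodesics of positive measure become chaotic? We prove that in dimension two it does. We begin with the background and an outline, and give the statements afterwards. Throughout, ``entropy'' means the entropy of the geodesic flow with respect to the Liouville measure.

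For topological entropy, generic positivity on positively curved spheres is due to Knieper and Weiss \cite{KW}. For the Liouville measure even examples were hard to find. Burago and Ivanov \cite{BI} constructed Finsler perturbations of the round $S^4$ with positive entropy. They left open whether this can be done with Riemannian metrics or in low dimensions; see also \cite{BCI}. Berger and Turaev \cite{BT} then found area-preserving maps of the disc which are close to the identity and have positive entropy. Liu, Liu, Ures and Zhang \cite{LLUZ} and, independently, Clarke \cite{Cl} recently realized these maps by nearly round Riemannian metrics on $S^2$. There is also a positively curved two-sphere with Bernoulli flow \cite{Ber}, and a density theorem for convex billiards \cite{Bil}.

These results do not tell what happens for a typical metric. The islands of Berger and Turaev are bounded by coinciding separatrices, which a generic perturbation splits. Moreover, entropy is upper semicontinuous here, so metrics of zero entropy are generic wherever they are dense. For $C^1$ area-preserving maps that are not Anosov, zero entropy is indeed generic \cite{Bo}. The possibility that the same holds in the smooth category is discussed in \cite[\S1.7]{BT}. To exclude it one needs \emph{open sets} of systems with positive entropy.

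We produce such open sets in two steps. First we design an area-preserving map of the disc, all of whose small smooth perturbations have positive entropy. Since this property is open, there is no need to realize the map exactly by a geodesic flow. An approximation is enough, and the second step obtains one by elementary conformal changes of the metric.

\subsection*{Surfaces}
All metrics are $C^\infty$ and Riemannian, and the space of metrics carries the $C^\infty$ topology unless we say otherwise. A closed geodesic is \emph{non-hyperbolic} if the eigenvalues of its linearized return map lie on the unit circle. It is \emph{elliptic} if in addition they are not real. We identify the unit tangent bundles of different metrics by rescaling vectors.

Call a relatively compact open invariant set of the flow \emph{chaotic} if the top Lyapunov exponent is positive on a subset of it of positive Liouville measure. By Pesin's formula \cite{Pe}, the flow has positive entropy on such a set.

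\begin{theorem}\label{t:main}
There is an integer $r_0$ with the following property. Let $\gamma$ be a non-hyperbolic closed geodesic of a metric $g$ on a surface, and $U$ a neighborhood of its orbit in the unit tangent bundle. Then arbitrarily $C^\infty$-close to $g$ there is a metric $\tilde g$ such that \emph{every} metric sufficiently $C^{r_0}$-close to $\tilde g$ has a chaotic set contained in $U$.

The metric $\tilde g$ can be chosen conformal to $g$ and equal to $g$ outside a prescribed neighborhood of $\gamma$.
\end{theorem}

For a closed surface, let $\mathcal E$ be the interior of the set of metrics with positive entropy.

\begin{theorem}\label{t:generic}
\textup{(1)} On $S^2$, the set $\mathcal E$ is dense among the metrics whose curvature satisfies $\min K>\frac14\max K$. In particular, positive entropy holds on an open and dense subset of a neighborhood of the round metric.

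\textup{(2)} On every closed surface, $\mathcal E$ is $C^2$-dense in the space of all metrics.
\end{theorem}

Burago and Ivanov also gave a Finsler example in which entropy is generated in every tube around one closed geodesic. On surfaces this turns out to be the generic behavior, see Corollary \ref{c:local}.

\subsection*{Higher dimensions}
Openness lets us pass to higher dimensions by symplectic reduction. Let $O(n-1)$ act on $S^n\subset\R^2\times\R^{n-1}$ through the second factor.

\begin{theorem}\label{t:spheres}
Let $n\ge3$. Every $C^\infty$ neighborhood of the round metric of $S^n$ contains a nonempty relatively open set of $O(n-1)$-invariant metrics with positive entropy. In particular, it contains real-analytic metrics of positive curvature and positive entropy.
\end{theorem}

\begin{remark*}
We do not prove $C^\infty$ density in Theorem \ref{t:generic}(2). It would follow if every metric could be $C^\infty$-approximated by Anosov metrics or by metrics with a non-hyperbolic closed geodesic. Nor can we remove the symmetry in Theorem \ref{t:spheres}, because we use invariant circles to confine trajectories.
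\end{remark*}

\subsection*{Sources of the method}
The first step owes much to the proof of positive entropy for the standard map by OpenAI \cite{OA}; see also Slijep\v cevi\'c \cite{Sl}. We take two ideas from \cite{OA}. One is to bound the measure of points carrying a vector contracted in both time directions, by comparing past and future at matching scales. The other is a product estimate across an expanding piece of orbit.

The theorem of \cite{OA} concerns the sine family itself, and we use none of its statements. Our model has a built-in asymmetry between past and future, which makes the first estimate stable under perturbations. We replace the limit measures of \cite{OA} by a quadratic inequality.

The passage from the torus to the disc goes back to Katok \cite{Ka}. The second step follows the route of \cite{GT,GTS,BT}: from an elliptic orbit to a band of homoclinic orbits, and then to H\'enon-like maps. Our task there is to stay within Riemannian metrics.

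\section{Preliminaries}

For $A\in SL(2,\R)$ let $e(A)$ be a most contracted unit vector, so that $|Ae(A)|=\|A\|^{-1}$. Recall that $\|A^{-1}\|=\|A\|$. For every unit vector $v$,
\be\label{e:sv}
 \|A\|\,|v\wedge e(A)|\le |Av|\le \|A\|^{-1}+\|A\|\,|v\wedge e(A)| .
\ee
Applying the left inequality to $A'$ and $v=e(A)$ gives
\be\label{e:angle}
 |e(A)\wedge e(A')|\le \frac{\|A'A^{-1}\|}{\|A\|\,\|A'\|}.
\ee

We use the maximal ergodic inequality in the following form. For a measure-preserving map and a set $Z$, consider the points for which some initial piece of the orbit spends a fraction at least $c$ of its time in $Z$. Their measure is at most $1/c$ times that of $Z$.

\begin{lemma}\label{l:porous}
Let $E\subset[0,1)$ and $q\in\mathbb N$. Call a dyadic interval \emph{porous} if it contains a dyadic interval which is $2^q$ times shorter and misses $E$. If every point of $E$ lies in at least $n$ porous intervals, then the outer measure of $E$ is at most $q(1-2^{-q})^{n/q}$.
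\end{lemma}

\begin{proof}
The dyadic intervals whose generation has a given residue mod $q$ form $2^q$-ary trees. Distribute Lebesgue measure down these trees evenly, except that at a porous interval one child missing $E$ receives nothing. Each point of $E$ lies in at least $n/q$ porous intervals for some residue. For that residue it lies in an interval whose mass is at least $(1-2^{-q})^{-n/q}$ times its length. Sum over the maximal such intervals and over the residues.
\end{proof}

Return maps of geodesic flows are taken on sections over arcs in the surface. Restricting unit co-vectors to the arc identifies such a section with an open subset of the cotangent bundle of the arc. The area form on the section is then independent of the metric. A return map along a fixed finite piece of trajectory depends continuously in $C^r$ on the metric in $C^{r+1}$.

A foliation of a disc in a surface by oriented geodesics consists of the gradient lines of a function $u$ with $|du|_g=1$. Indeed, the 1-form $\alpha$ dual to the unit tangent field $X$ satisfies $\iota_Xd\alpha=0$, so in dimension two it is closed. The next lemma joins two such foliations. Constructions of this kind appear in \cite{Do} and \cite{BI}.

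\begin{lemma}\label{l:glue}
Let $Q=\{|t|,|y|\le\delta\}$, $\delta\le1$, be a coordinate box, and let $|du^\pm|_g=1$ on $Q$. Suppose that the gradient lines of $u^-$ go in the direction of increasing $t$ with $|dy/dt|\le\frac1{10}$, and that $\delta^{-1}\|u^+-u^-\|_{C^1}$ is small enough.

Then there is a conformal metric $\tilde g$, equal to $g$ outside $Q$, such that every gradient line of $u^-$ entering $Q$ with $|y|\le\delta/10$ continues as a $\tilde g$-geodesic which leaves $Q$ along a gradient line of $u^+$. The metric $\tilde g$ depends smoothly on $u^+$. If $\|u^+-u^-\|_{C^{k+1}}\le1$, then
$$
 \|\tilde g-g\|_{C^k}\le C\delta^{-2k-2}(1+\|u^-\|_{C^{k+1}})\|u^+-u^-\|_{C^{k+1}},
$$
where $C$ depends only on $k$ and on bounds for $g$ in the coordinates.
\end{lemma}

\begin{proof}
Let $\chi$ rise from $0$ to $1$ within $[-\frac12,\frac12]$. Let $\chi_1$ equal $1$ on this interval and have support in $(-1,1)$. Put
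$$
 u=u^-+\chi(t/\delta)(u^+-u^-),\qquad
 \tilde g=\bigl(1+\chi_1(y/\delta)(|du|_g^2-1)\bigr)g .
$$
In the strip $|y|\le\delta/2$ we have $|du|_{\tilde g}=1$, so the gradient lines of $u$ are $\tilde g$-geodesics there. Those entering with $|y|\le\delta/10$ stay in this strip. The estimate follows from the formula.
\end{proof}

\section{A stable model}

The goal of this section is the following statement.

\begin{proposition}\label{p:disc}
There are an integer $r$ and an area-preserving diffeomorphism $\Phi$ of a closed round disc $\mathbb D\subset\R^2$ with the following property. Every smooth area-preserving embedding $\mathbb D\to\R^2$ sufficiently $C^r$-close to $\Phi$ has an invariant open topological disc in which the top Lyapunov exponent is positive on a set of positive area.
\end{proposition}

Most of the work is done on the torus $\T=\R^2/\Z^2$, whose area we denote by $m$.

\subsection*{The construction}
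Let $A=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ and let $\lambda>1$ be its larger eigenvalue. We use orthonormal local coordinates $(x,y)$ in which $A=\operatorname{diag}(\lambda,\lambda^{-1})$, and call their directions horizontal and vertical. For a large integer $k$ put
$$
 M=\lambda^k,\qquad \Lambda=\operatorname{diag}(M,M^{-1}),\qquad \kappa=M^{-3}.
$$
Constants in this section do not depend on $M$, and $o(1)$ refers to $M\to\infty$.

The map $A$ fixes the four points with $2z=0$. Near each of them it is the time-one map of the Hamiltonian $xy\log\lambda$. Fix an even Hamiltonian on $\R^2$ which equals $xy\log\lambda$ outside the unit disc and $(x^2+y^2)^2$ near the origin. Let $G$ be its time-one map. Define $\bar A$ by replacing $A$ near each of the four points with $z\mapsto M^{-2}G(M^2z)$. Then $\bar A^k=A^k$ outside the $O(M^{-1})$-neighborhood of these points, and $\bar A^k$ is an integrable twist very close to them.

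Fix a small coordinate rectangle $\Pi$ disjoint from $-\Pi$ and from the four points. Let $\sigma$ be the indicator function of $\Pi\cup-\Pi$. Let $\chi$ equal $1$ on $\Pi$ and $0$ outside its $M^{-1/4}$-neighborhood, with $|D^j\chi|\le C_jM^{j/4}$. Let $S$ be the time-one map of the even Hamiltonian which equals $\kappa\chi y^2/2$ near $\Pi$ and vanishes away from $\pm\Pi$. Thus $DS=I+O(M^{-5/2})$. Our model is
$$
 F_0=\bar A^k\circ S .
$$
It commutes with $z\mapsto-z$.

Let $B$ be the $3M^{-1/4}$-neighborhood of the union of the four points and the boundaries of $\pm\Pi$. Then $m(B)=o(1)$, and $F_0$ is affine on the $M^{-1/4}$-ball about any point outside $B$.

From now on $F$ is any smooth area-preserving diffeomorphism of $\T$ such that $F^{\pm1}$ is $M^{-100}$-close to $F_0^{\pm1}$ in $C^4$. It has the following properties, for some integer constant $C_0\ge1$.

\smallskip
(F1) The derivatives of $F^{\pm1}$ of orders $1$ to $4$ are bounded by $M^{C_0}$. This is because $|D^j\bar A^{\pm1}|\le CM^{2(j-1)}$ and $C^k$ is a fixed power of $M$.

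(F2) If $z\notin B$, then
$$
 DF(z)=\Lambda\begin{pmatrix}1&\kappa\sigma(z)\\0&1\end{pmatrix}+O(M^{-100}).
$$
The derivatives of orders $2$ to $4$ are at most $M^{-100}$ for $F$ on the $M^{-1/2}$-ball about $z$, and for $F^{-1}$ on the $M^{-3/2}$-ball about $F(z)$.

(F3) The diffeomorphism $\hat F=A^k\circ S+(F-F_0)$ agrees with $F$ outside $B$, and $D\hat F=\Lambda(I+O(M^{-5/2}))$ everywhere. Hence $D\hat F(z)^{-1}D\hat F(z')=I+O(M^{-1/2})$ for all $z,z'$, and the same holds for $\hat F^{-1}$.

\begin{proposition}\label{p:torus}
If $M$ is large, then for every such $F$ the set of points $z$ with $\|DF^j(z)\|\ge M^{0.9j}$ for all $j\ge1$ has area at least $0.9$.
\end{proposition}

Write $z_j=F^j(z)$, $A_j=DF^j(z)$ and $e_j=e(A_j)$ for $j\in\Z$. The step between $z_j$ and $z_{j+1}$, in either direction, is \emph{bad} if $z_j\in B$ and \emph{clean} otherwise. The derivative of a clean step has norm between $M/2$ and $2M$.

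\subsection*{Cancellations are rare}
Expansion accumulated in the past is lost in the future if one vector is contracted in both directions. Along clean steps, the direction contracted in the past is horizontal. The direction contracted in the future jumps each time the orbit crosses a side of $\Pi$. The next lemma says that the bad steps can rarely make these two directions match.

\begin{lemma}\label{l:cancel}
There are constants $\eta_*,\gamma,C>0$ such that the following holds for large $M$. Let $W_n$ be the set of points $z$ for which at most $\eta_*n$ of the steps between $z_{-n}$ and $z_n$ are bad, and some $v\ne0$ satisfies
$$
 |A_nv|,\ |A_{-n}v|\le M^{-(1-\eta_*)n}|v| .
$$
Then $m(W_n)\le Ce^{-\gamma n}$.
\end{lemma}

\begin{proof}
We may assume that $n$ exceeds a large constant.

\emph{Step 1: patterns.}
For $z\in W_n$ choose $v$ as above and $f\in\{\pd_x,\pd_y\}$ so that $f\wedge v=1$ and $|v|\le2$. Put $f_j=A_jf$ and $v_j=A_jv$. Since $f_j\wedge v_j=1$, we have $|f_{\pm n}|\ge\frac12M^{(1-\eta_*)n}$.

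Traverse both halves of the orbit starting from $z$. Let $\ep=10^{-4}$. Call a step \emph{regular} if it is clean, stretches $f_j$ by a factor at least $M^{1-\ep}$, and shrinks $v_j$ by a factor at least $M^{1-\ep}$. A clean step changes lengths by a factor at most $2M$, and a bad one by at most $M^{C_0}$. Therefore, given $\theta>0$, at most $\theta n$ steps are irregular if $\eta_*$ is small and $M$ is large.

The \emph{pattern} of $z$ consists of $f$ and the set of irregular steps. There are at most $2\sum_{t\le\theta n}\binom{2n}t$ patterns, and the exponential rate of this number tends to $0$ with $\theta$.

Fix a pattern and a unit segment parallel to $f$. Let $E$ be the set of points of $W_n$ on this segment that have this pattern. We will show that each point of $E$ lies in at least $n/4$ porous intervals, with $q$ independent of $\theta$. The lemma then follows from Lemma \ref{l:porous} and Fubini's theorem, by taking $\theta$ small.

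Let $\ep'=\ep/(C_0+31)$. Call $i\ge1$ a \emph{good} forward index if
\begin{itemize}
\item the $30$ steps following $z_i$ are regular, and
\item for each $0\le l<i$, at most $\ep'(i-l)$ of the steps between $z_l$ and $z_i$ are irregular.
\end{itemize}
Define good backward indices in the same way. By the maximal inequality on $\Z$, at most $C\theta n+C$ indices on each side are not good.

On the forward half, the \emph{slope} of a vector is the ratio of its horizontal component to its vertical one. On the backward half it is the inverse ratio. At the start of a regular step, the slope $s_j$ of $v_j$ has absolute value at most $1$. By (F2), along regular steps
$$
 s_j=-\kappa\sigma(z_j)+M^{-2}s_{j+1}+O(M^{-90}),\qquad
 |s_{-j}|\le2M^{-2}|s_{-j-1}|+M^{-90}.
$$
Hence at good indices $i$ (forward) and $j$ (backward),
\be\label{e:slopes}
 s_i=-\kappa\sigma(z_i)+o(\kappa),\qquad |s_{-j}|\le M^{-50}.
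\ee
Goodness depends only on the pattern, so \eqref{e:slopes} holds at all points of $E$.

\emph{Step 2: the effect of earlier steps is almost quadratic.}
Fix $z\in E$, a good forward index $i$ and a constant $L$. Put $D=|f_i|$ and let $|\xi|\le L/D$. We claim that
\be\label{e:position}
 F^i(z+\xi f)=z_i\pm\xi D\,\pd_x+o(1),
\ee
and that there is a polynomial $Q$ of degree at most $2$ with the following property. If the vector $DF^i(z+\xi f)(v+\beta f)$ has slope $s$ with $|s|\le1$, then
\be\label{e:quadratic}
 \beta=Q(\xi)+D^{-2}\bigl((1+o(1))(s-s_i)+O(M^{-26})\bigr).
\ee

The steps before and after $z_i$ are regular. So $f_i$ is almost horizontal, $v_i$ is almost vertical, and $D|v_i|=1+o(1)$. For $0\le l\le i$ write $d=i-l$ and $D_l=M^{-d}D$. Let $P_l$ be the matrix with columns $f_l/D_l$ and $D_lv_l$. It has determinant $1$, and goodness of $i$ gives
\be\label{e:frames}
 \|P_l\|\le4M^{2\ep d}.
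\ee
Consider the maps and curves
$$
 G_l(\zeta)=P_{l+1}^{-1}\bigl(F(z_l+P_l\zeta)-z_{l+1}\bigr),\qquad
 c_l(\xi)=P_l^{-1}\bigl(F^l(z+\xi f)-z_l\bigr),
$$
defined using lifts to $\R^2$. Write $c_l=(x_l,y_l)$. We have $DG_l(0)=\Lambda$, $c_{l+1}=G_l\circ c_l$ and $c_0(\xi)=(D_0\xi,0)$.

Put $K_l=M^{d/100}$. On the ball $|\zeta|\le2LM^{-d}$, the derivatives of $G_l$ of orders $2$ to $4$ are at most $M^{-30}K_l$. For $d\ge1/\ep'$ this follows from (F1) and \eqref{e:frames}. For smaller $d$ the step is clean and $|P_l\zeta|\le M^{-1/2}$, so it follows from (F2). In particular $DG_l=\Lambda+O(M^{-30-0.9d})$ on this ball. By induction on $l$, the curve $c_l$ stays in the ball and
\be\label{e:curve}
 c_l'=D_l\,(1+o(1),\,o(1)),\qquad |c_l^{(p)}|\le K_l^{p-1}D_l^p\quad(p=2,3,4).
\ee
The first estimate holds because the errors in $DG_l$ are summable. For the second, the chain rule gives $|c_{l+1}^{(p)}|\le3MK_l^{p-1}D_l^p\le K_{l+1}^{p-1}D_{l+1}^p$. For $l=i$ we obtain \eqref{e:position}.

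Let $\mathcal A_l(\xi)=P_l^{-1}DF^l(z+\xi f)$, so that $\mathcal A_lf=c_l'$. Define $a_l(\xi)$ by requiring that the first component of $\mathcal A_l(v+a_lf)$ vanish. Since $\det\mathcal A_l=1$,
\be\label{e:image}
 \mathcal A_l(v+\beta f)=(\beta-a_l)c_l'+(0,1/x_l').
\ee
Take $\beta=a_l$ and apply $DG_l$. This yields
$$
 a_0=0,\qquad a_l-a_{l+1}=\frac{(DG_l(c_l))_{12}}{x_l'\,x_{l+1}'} .
$$
By \eqref{e:curve}, the third derivative of the right-hand side is at most $CM^{-27}K_l^4D_l$. Summing over $l$, we get $|a_i'''|\le M^{-27}D$. So $a_i$ differs from its quadratic Taylor polynomial $Q$ by $O(M^{-27}D^{-2})$.

Let $\tau$ be the ratio of the first component of \eqref{e:image} to the second, for $l=i$. The form of $P_i$ gives $\tau=(1+o(1))(s-s_i)$. Solving for $\beta$,
$$
 \beta-a_i=\frac{\tau}{x_i'(x_i'-\tau y_i')}=(1+o(1))\,\tau D^{-2}.
$$
This proves \eqref{e:quadratic}.

The same argument applies to a good backward index $j$, up to the sign of $\tau$. There we use the shorter interval $|\xi|\le L/(M|f_{-j}|)$, so that the arcs fit into the smaller balls in (F2).

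\emph{Step 3: matching the scales.}
By \eqref{e:frames}, the numbers $|f_i|$ for successive good forward indices grow by factors at least $M^{1/2}$. For a good $i\in[2,n/2]$ let $j\ge0$ be the first index with $|f_{-j-1}|>|f_i|/M$. It exists because $|f_i|<|f_{-n}|$. Each $j$ arises from at most $2C_0+1$ indices $i$. So for small $\theta$ there are at least $n/4$ good $i$ for which $j$ is good as well. For these,
$$
 \frac{D}{2M^2}\le|f_{-j}|\le \frac DM,\qquad D=|f_i| .
$$

Let $z+\xi f\in E$ with $|\xi|\le L/D$. The vector chosen at this point has the form $v+\beta f$. Apply Step 2 on both sides and use \eqref{e:slopes}. The backward side says that $\beta$ is a quadratic polynomial in $\xi$ up to $O(M^{-22}D^{-2})$. Comparing with the forward side, we find a polynomial $Q_1$ of degree at most $2$ such that
\be\label{e:jump}
 \sigma\bigl(F^i(z+\xi f)\bigr)=Q_1(\xi)+o(1)
\ee
for all these $\xi$.

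The horizontal foliation of $\T$ is minimal. So there are constants $L_0,a>0$ such that every horizontal segment of length $L_0$ contains a subsegment of length $2a$ centered at a point in the middle third of a vertical side of $\Pi$. Take $a$ so small that one half of the subsegment lies in $\Pi$ and the other lies outside $\Pi$ and away from $-\Pi$.

Put $L=2L_0$ and consider the dyadic interval containing $z$ whose length is in $[L_0/D,L/D)$. By \eqref{e:position} its image under $F^i$ follows such a subsegment. Cut the corresponding parameter interval into $16$ equal parts, numbered starting from the outer end. If parts $1$, $3$, $5$ and $15$ all met $E$, then \eqref{e:jump} would give $Q_1=o(1)$ at three well separated points and $Q_1=1+o(1)$ at a fourth. This contradicts the Lagrange interpolation formula.

So one part misses $E$, and the dyadic interval is porous with $q$ depending only on $L_0/a$. Different indices $i$ give different intervals. This finishes the proof.
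\end{proof}

\subsection*{A quadratic inequality}
Fix $\eta=\min\{\eta_*/6,\,1/100\}$. We will choose a large integer $n_1$, and after that $M$.

Let $\D$ be the set of points $z$ such that, for some $j\ge1$, at least $j/n_1$ of the first $j$ forward steps, or of the first $j$ backward steps, are bad. Then $m(\D)\le2n_1m(B)=o(1)$. For $z\notin\D$ the first $n_1$ steps in each direction are clean. Hence for such $z$,
\be\label{e:notD}
 \|A_{\pm j}\|=(1+o(1))M^j\quad(j\le n_1),\qquad
 \|A_{\pm j}\|\le M^{(1+\eta)j}\quad(j\ge0).
\ee
Define
$$
 \Gamma_N^\pm(\alpha)=\{z:\ \|A_{\pm j}(z)\|<M^{(1-\alpha)j}\text{ for some }1\le j\le N\},
$$
and let $p_N$ be the area of $\Gamma_N^+(\frac1{10})\cup\Gamma_N^-(\frac1{10})$. We must bound $p_N$ uniformly in $N$.

Along an orbit write $\ell(a,b)=\log_M\|DF^{b-a}(z_a)\|$. This function is symmetric, satisfies the triangle inequality, and lies between $0$ and $C_0|a-b|$.

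The first lemma allows us to change the threshold $\alpha$.

\begin{lemma}\label{l:threshold}
For $\alpha\ge\eta/2$ we have $m(\Gamma^\pm_N(\alpha))\le\frac8\alpha\,(p_N+m(\D))$.
\end{lemma}

\begin{proof}
Call a time $t$ \emph{sound} if $z_t$ lies outside $\D$ and outside both sets $\Gamma^\pm_N(\frac1{10})$. At such a point $e_1$ is almost vertical. By \eqref{e:angle},
$$
 |e_j\wedge e_{j+1}|\le\|DF(z_{t+j})\|\,M^{-0.9(2j+1)}\qquad(1\le j<N),
$$
and the sum of these bounds is $o(1)$. So $e_j$ is almost vertical for $1\le j\le N$. Likewise $e_{-j}$ is almost horizontal. By \eqref{e:angle} again,
$$
 \ell(a,b)\ge\ell(a,t)+\ell(t,b)-\log_M2
$$
whenever $t\in[a,b]$ is sound and $b-a\le N$.

Split $[0,n]$, where $n\le N$, at all its sound times. If $u$ of its times are not sound, at least $n-2u$ of the pieces are single clean steps. Thus $\ell(0,n)\ge(1-o(1))n-2u$. If $\ell(0,n)<(1-\alpha)n$, then $u\ge\alpha(n+1)/8$. Now apply the maximal inequality. The backward case is the same.
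\end{proof}

The second lemma says that slow growth in the future and slow growth in the past are almost independent.

\begin{lemma}\label{l:product}
Let $Z_N=\D\cup(\Gamma_N^+(\eta)\cap\Gamma_N^-(\eta))$. Then
$$
 m(Z_N)\le m(\D)+C\,(p_N+m(\D))^2,
$$
where $C$ does not depend on $n_1$ or $N$.
\end{lemma}

\begin{proof}
We cover the two sets by thin vertical and horizontal strips.

Let $j_0=20C_0$. The \emph{hybrid orbit} $(z'_j)$ of a point $z'\in\R^2$ is obtained by applying the lift of $\hat F$ for the first $j_0$ steps and the lift of $F$ afterwards. For $z'\notin\D$ it is the true orbit.

Let $z\in\Gamma_N^+(\eta)\setminus\D$, and let $n=n(z)$ be the first index with $\|A_n\|<M^{(1-\eta)n}$. Then $n_1<n\le N$, and $\|A_j\|\ge M^{(1-2\eta)j}$ for $j\le n$. Put $R=1/100$ and
$$
 S_\rho(z)=\{z':\ |z_j'-z_j|\le\rho M^{-j/2}\text{ for }0\le j\le n\}.
$$
We claim that there is a number $\omega=\omega(z)>0$ such that:
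\begin{enumerate}
\item $S_R(z)$ has area at least $\omega/C$;
\item $S_{2R}(z)$ lies within horizontal distance $C\omega$ of a $\frac1{10}$-Lipschitz graph over the vertical axis;
\item $S_R(z)\subset\Gamma_N^+(\eta/2)\cup\D$.
\end{enumerate}

By \eqref{e:angle}, $|e_j\wedge e_n|\le2M^{C_0-2(1-2\eta)j}$. Then \eqref{e:sv} and \eqref{e:notD} give
\be\label{e:decay}
 |A_je_n|\le M^{C_0+1-(1-5\eta)j}\qquad(j\le n).
\ee
For $j\le n_1/3$ the slope of $A_je_n$ is less than $1/M$ in absolute value. Otherwise its horizontal component would grow by a factor at least $M/2$ at each step up to time $n_1$, contrary to \eqref{e:decay}.

Let $v$ be the multiple of $e_n$ with $\pd_x\wedge v=1$, and let $f_j=A_j\pd_x$. Let $P_j$ have columns $M^{-j}f_j$ and $M^jA_jv$. Then $\det P_j=1$ and
$$
 P_j=I+o(1)\quad(j\le n_1/3),\qquad \|P_j\|\le2M^{6\eta j}\quad(j\le n).
$$
Use the coordinates $\zeta_j=P_j^{-1}(z'_j-z_j)$. On the ball $|z_j'-z_j|\le2RM^{-j/2}$, the $j$th hybrid step takes the form $\Lambda\circ(\mathrm{id}+E_j)$ with $E_j(0)=0$. For $j<j_0$ the Lipschitz constant of $E_j$ is $O(M^{-1/2})$ by (F3). For $j\ge j_0$ it is at most $\|P_j\|^2M^{2C_0-j/2}\le M^{-j/4}$ by (F1). Extend $E_j$ to the plane by composing with the nearest point projection onto the ball. These bounds remain valid. Put $E_j=0$ for $j\ge n$.

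The extended maps form a uniformly hyperbolic sequence, and the Lipschitz constants of the $E_j$ have sum $o(1)$. The Hadamard--Perron graph transform \cite[\S6.2]{KH} gives an $o(1)$-Lipschitz function $\varphi$ such that the orbit of $\zeta_0=(\varphi(y),y)$ satisfies $|\zeta_j|\le2M^{-j}|y|$. Hence for this orbit
\be\label{e:stable}
 |P_j\zeta_j|\le4M^{-j/2}|y|\qquad(j\le n).
\ee

Now take two orbits whose initial difference $\Delta_0=(\Delta x,\Delta y)$ satisfies $|\Delta y|\le|\Delta x|$. The first component of their difference $\Delta_j$ is $(1+o(1))M^j\Delta x$. The ratio $b_j$ of its second component to its first satisfies $|b_{j+1}|\le2M^{-2}(|b_j|+2\operatorname{Lip}E_j)$. So $b_j=o(1)$ for $j\ge1$, and $|b_j|\le M^{-j/5}$ for $j\ge n_1/3$. In both ranges $\|P_j\|^2b_j=o(1)$, whence
\be\label{e:unstable}
 |P_j\Delta_j|=(1+o(1))\,|f_j|\,|\Delta x|\qquad(1\le j\le n).
\ee

Let $\omega=\min_{j\le n}M^{-j/2}/|f_j|$, and compare the orbit of $(x,y)$ with that of $(\varphi(y),y)$. Suppose $|y|\le R/8$ and $|x-\varphi(y)|\le R\omega/4$. By \eqref{e:stable} and \eqref{e:unstable} the orbit stays in the balls defining $S_R(z)$, so it is a hybrid orbit. This proves (1). Conversely, the same estimates show that points of $S_{2R}(z)$ satisfy $|x-\varphi(y)|\le C\omega$. This proves (2).

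Finally let $z'\in S_R(z)\setminus\D$. Applying \eqref{e:unstable} to infinitesimal differences in the directions $(1,0)$ and $(1,1)$ gives $\|DF^n(z')\|\le C|f_n|<M^{(1-\eta/2)n}$. This proves (3).

Choose a maximal family of sets $S_R(z)$ which are disjoint in $\T$, selecting them in order of increasing $n(z)$. It is finite by (1). By the triangle inequality, the corresponding sets $S_{2R}(z)$ cover $\Gamma_N^+(\eta)\setminus\D$. By (1), (3) and Lemma \ref{l:threshold}, the sum of their widths $\omega(z)$ is at most $C(p_N+m(\D))$.

The same argument for $F^{-1}$ covers $\Gamma_N^-(\eta)\setminus\D$ by horizontal strips, with the same bound on the total width. By (2), a vertical strip of width $\omega$ and a horizontal one of width $\omega'$ meet in a set of area at most $C\omega\omega'$. Summing over all pairs proves the lemma.
\end{proof}

The third lemma says that a piece of orbit with slow growth usually contains many points of $Z_N$. Write $n'=\lfloor n/(100C_0)\rfloor$.

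\begin{lemma}\label{l:slow}
With $C$ independent of $n_1$ and $N$,
$$
 p_N\le C\,m(Z_N)+2\sum_{n>n_1}(n+1)\,m(W_{n'}).
$$
\end{lemma}

\begin{proof}
Let $z\in\Gamma_N^+(\frac1{10})\setminus\D$. The backward case is symmetric. There is $n\in(n_1,N]$ with $\ell(0,n)<0.9n$. Let $c=\eta/(1000C_0^2)$. By the maximal inequality, outside a set of area $2m(Z_N)/c$ at most $cn$ of the points $z_0,\dots,z_n$ lie in $Z_N$. It suffices to show that in this case $z_t\in W_{n'}$ for some $t\in[0,n]$.

Let $t$ be the first time in $[0,n]$ with $z_t\notin Z_N\cup\Gamma_N^+(\eta)$, or $t=n$ if there is none. Let $s$ be the last earlier time with $z_s\notin Z_N$, or $s=0$ if there is none. In the former case $z_s\notin\Gamma_N^-(\eta)$. We have $t-s\le2cn$, and $4C_0cn\le\eta n'$. Therefore
\be\label{e:sides}
\begin{aligned}
 \ell(t,t+j)&\ge(1-\eta)j &&(0\le j\le n-t),\\
 \ell(t-j,t)&\ge(1-\eta)j-\eta n' &&(0\le j\le t).
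\end{aligned}
\ee
If $t<n'$ or $n-t<n'$, the triangle inequality gives $\ell(0,n)>0.9n$. So $n'\le t\le n-n'$, and in particular $z_t\notin\D$.

Now take $A_j$ and $e_j$ at the point $z_t$. By \eqref{e:angle} and \eqref{e:sides},
$$
 |e_{n-t}\wedge e_{-t}|\le M^{\ell(0,n)-\ell(0,t)-\ell(t,n)}\le M^{-0.08n}\le M^{-2n'}.
$$
For $j\ge n'$ within the ranges in \eqref{e:sides} we have $\|A_{\pm j}\|\ge M^{(1-2\eta)j}$. Summing \eqref{e:angle} over consecutive indices, we get
$$
 |e_{n'}\wedge e_{-n'}|\le M^{C_0+1-2(1-2\eta)n'}.
$$
By \eqref{e:sv} and \eqref{e:notD}, $|A_{\pm n'}e_{n'}|\le M^{-(1-6\eta)n'}$ if $n_1$ is large. Since $z_t\notin\D$, the condition on bad steps also holds. Thus $z_t\in W_{n'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:torus}]
Let $\delta=m(\D)+\sum_{n>n_1}(n+1)m(W_{n'})$. By Lemma \ref{l:cancel} we can make $\delta$ as small as we wish, uniformly in $F$, by choosing $n_1$ and then $M$ large.

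For $N\ge n_1$ we have $\Gamma_{N+1}^\pm(\frac1{10})\subset\Gamma_N^\pm(\frac1{20})$ by (F1). So Lemmas \ref{l:threshold}, \ref{l:product} and \ref{l:slow} give a constant $K\ge2$, independent of $n_1$, such that
$$
 p_{N+1}\le K(p_N+\delta),\qquad p_N\le K(p_N^2+\delta)\qquad(N\ge n_1).
$$
Also $p_{n_1}\le\delta$ by \eqref{e:notD}.

Arrange that $\delta\le1/(6K^3)$. If $p_N\le2K\delta$, the first inequality gives $p_{N+1}\le3K^2\delta\le1/(2K)$. The second then gives $p_{N+1}\le2K\delta$. Hence $p_N\le2K\delta<0.1$ for all $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:disc}]
Fix $M$ as in Proposition \ref{p:torus}. The quotient of $\T$ by $z\mapsto-z$ is a sphere with four branch points. Let $(\rho,\vartheta)$ be symplectic polar coordinates at one of the four points of $\T$, and use $(\rho/2,2\vartheta)$ as symplectic polar coordinates on the quotient. Then the area form and $F_0$ descend smoothly, and the quotient map is an integrable twist near each branch point.

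Remove a small invariant open disc around one branch point. By Moser's theorem on area forms, the rest can be identified with a round disc $\mathbb D$, preserving area. Let $\Phi$ be the induced map.

Let $\Phi'$ be an area-preserving embedding close to $\Phi$. A closed curve in $\mathbb D$ and its image enclose equal areas. So Moser's twist theorem \cite{Mo} applies if $\Phi'$ is $C^r$-close to $\Phi$ for a suitable $r\ge5$. It gives an invariant circle near $\pd\mathbb D$ and one around each of the three remaining branch points. The region $\Omega$ between these four circles is invariant.

Away from the branch points and from $\pd\mathbb D$, lift $\Phi'$ to a map close to $F_0$. On a fixed annulus just inside each lifted circle, the lift differs from $F_0$ by an exact symplectic map close to the identity. Cutting off its generating function, we obtain an area-preserving diffeomorphism $F$ of $\T$ which is $C^4$-close to $F_0$ and covers $\Phi'$ over $\Omega$. The preimage of $\Omega$ has area greater than $\frac12$. By Proposition \ref{p:torus}, the exponent is positive on a subset of it of positive area. The outer circle bounds the required invariant disc.
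\end{proof}

\section{Proof of Theorem \ref{t:main}}

All perturbations in this section are conformal and supported near $\gamma$, and all trajectories that we use stay in $U$. We may assume that $\gamma$ is prime. Choose a short arc $T$ of $\gamma$ which the rest of $\gamma$ does not meet, and Fermi coordinates $(t,y)$ along $T$. Let $P$ be the return map on the section at the beginning of $T$.

The first lemma is a jet computation in the spirit of Klingenberg and Takens \cite{KT}.

\begin{lemma}\label{l:resonance}
Arbitrarily close to $g$ there is a smooth family of metrics $g_\mu$, defined for small $\mu$, for which $\gamma$ is a geodesic and the following holds. There are a rotation $R$ of order $q\ge5$ and numbers $b,\nu\ne0$ such that, for every large $K$, in suitable symplectic coordinates depending smoothly on $\mu$,
\be\label{e:nf}
 P_\mu=R\circ\phi^1_{H_\mu}+O(|z|^K).
\ee
Here $\phi^1_{H_\mu}$ is the time-one map of an $R$-invariant polynomial. In symplectic polar coordinates,
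$$
 H_\mu=h_\mu(\rho)+(\nu+O(\mu))\rho^{q/2}\cos q\vartheta+O(\rho^{q/2+1}),
$$
where $h_\mu(\rho)=\mu\rho+(b+O(\mu))\rho^2+O(\rho^3)$.
\end{lemma}

\begin{proof}
Let $\chi(t)\ge0$ be a bump function with small support in $T$. Multiply the metric by $e^{2a}$, where $a=\ep\chi(t)y^k$ near $y=0$ and $k\ge2$. Then $\gamma$ remains a geodesic. With $t$ as time, the Hamiltonian changes by $-\ep\chi(t)y^k$ plus terms of higher degree. So to leading order $P$ is composed with the time-one map of
\be\label{e:jet}
 -\ep\int\chi(t)\,Y_t(z)^k\,dt,
\ee
where $Y_t(z)$ is the value at $t$ of the Jacobi field with initial data $z$.

For $k=2$ the integral is a positive definite quadratic form. If $DP=\pm I$, the perturbed linear map is elliptic. If $DP$ is a nontrivial parabolic, its trace moves with nonzero speed, so it becomes elliptic for one sign of $\ep$. If $DP$ is elliptic, its rotation angle moves with nonzero speed. Hence we can make $DP$ conjugate to a rotation $R$ of finite order $q\ge5$.

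In a complex coordinate adapted to $R$ we have $Y_t(z)=\operatorname{Re}(\alpha_tz)$ with $\alpha_t\ne0$. For $k\ge3$, the perturbation does not change the terms of degree less than $k$ in the resonant Birkhoff normal form. In degree $k$ it adds the $R$-invariant part of \eqref{e:jet}. For $k=4$ this part is a nonzero multiple of $|z|^4$. For $k=q$ its coefficient at $z^q$ is nonzero, if the support of $\chi$ is small enough. So two more perturbations make $b\ne0$ and $\nu\ne0$.

A last perturbation with $k=2$, parametrized by the change of the rotation angle, gives the family $g_\mu$. Formula \eqref{e:nf} is the resonant Birkhoff normal form with a parameter.
\end{proof}

We say that a hyperbolic closed geodesic has a \emph{homoclinic band} if the stable and unstable curves of its return map share an arc.

\begin{lemma}\label{l:band}
Arbitrarily close to $g$ there is a metric having a hyperbolic closed geodesic with a homoclinic band.
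\end{lemma}

\begin{proof}
Fix $k$. We look for a $C^k$-small perturbation of $g_\mu$, where $\mu=-2bs^2$ and $s\to0$. Exponents denoted by $C$ depend on $q$ and $k$ but not on $K$. We choose $K$ last.

\emph{Step 1: the separatrices almost coincide.}
This is a standard fact, compare \cite{FS}. Let $\rho_s\sim s^2$ be the critical point of $h_\mu$, and put $\rho=\rho_s+\tau J$, where $\tau=s^{q/2}$. In the coordinates $(\vartheta,J)$, the map $\phi^1_{H_\mu}$ is the time-$\tau$ map of an $R$-invariant Hamiltonian $\bar H_s$. As $s\to0$, this Hamiltonian converges in $C^\infty$ to the pendulum $bJ^2+\nu\cos q\vartheta$. It has $q$ saddles, which $R$ permutes transitively. So they have the same energy, and neighboring saddles are joined by separatrices.

Let $n_s=q\lfloor1/\tau\rfloor$. The map $R$ is a translation in $\vartheta$, and each step is $O(\tau)$-close to $R$. So the errors in \eqref{e:nf} are multiplied by $O(1/\tau)$ over $n_s$ steps. Hence $P_\mu^{n_s}$ is $O(s^{K-C})$-close in $C^{k+5}$ to the time-$n_s\tau$ map of $\bar H_s$, and $n_s\tau\to q$.

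By the stable manifold theorem, the saddles of $P_\mu^{n_s}$ and compact pieces of their invariant curves are $O(s^{K-C})$-close in $C^{k+3}$ to those of $\bar H_s$. By local uniqueness, $P_\mu$ permutes these saddles as $R$ does. So they form one hyperbolic closed geodesic $\gamma_1$.

Near the middle of one separatrix choose points $z^-$ on the unstable curve and $z^+$ on the stable curve with the same $\vartheta$. The two curves are $O(s^{K-C})$-close there, also in the original coordinates.

\emph{Step 2: finding room for the perturbation.}
Let $\Sigma$ consist of the saddles and of the points $P_\mu^{-j}z^-$ and $P_\mu^jz^+$, $j\ge1$. If $q\mid j$, such a point has moved along the separatrix, and its angle differs from that of $z^-$ by at least $c\tau$. Otherwise it lies near another separatrix. So in the original coordinates $\Sigma$ is at distance at least $s^q$ from $z^-$. All but $O(\tau^{-1}\log\frac1s)$ of its points are within $s^{4q}$ of the saddles. Hence $\Sigma$ has an $s^{4q}$-net of at most $s^{-q}$ points.

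Geodesics near $\gamma$ are graphs $y(t)$ over $T$. The difference $w$ of two of them solves a linear second order equation with bounded coefficients. Thus $|w|+|w'|$ is comparable to its initial value $w_0$, and the set where $|w|\le\ep w_0$ has length $O(\ep)$.

It follows that, for all $t_0\in T$ outside a set of length $O(s^q)$, the graph starting at $z^-$ is at distance at least $\frac12s^{3q}$ at $t_0$ from every graph starting in $\Sigma$. The same remark applies to the Jacobi field given by the unit tangent vector of the unstable curve at $z^-$. So we can choose $t_0$, away from the ends of $T$, where in addition this field is bounded away from zero.

Let $Q$ be the box of size $\delta=s^{C_1}$ centered at the point of the first graph over $t_0$, where $C_1=C_1(q)$ is large. Arcs of length $O(\delta)$ of the two invariant curves around $z^\mp$ give two foliations of $Q$ by geodesics. The backward images of the unstable arc and the forward images of the stable arc have length $O(s^{-q}\delta)$. Therefore $Q$ is missed by $\gamma_1$, by the earlier parts of the geodesics of the first foliation, and by the later parts of those of the second.

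\emph{Step 3: gluing.}
Let $u^-$ and $u^+$ be the functions defining these two foliations, normalized to vanish at the center of $Q$. By the inverse function theorem their $C^{k+1}$ norms are $O(s^{-C})$, and that of their difference is $O(s^{K-C})$. Lemma \ref{l:glue} joins them by a perturbation of $C^k$ size $O(s^{K-C})$. This tends to $0$ if $K$ is large. By Step 2, the joined geodesics are asymptotic to $\gamma_1$ in both directions.
\end{proof}

The next lemma is a Riemannian version of the rescaling lemmas of \cite{GTS,BT}. For a function $\Psi$ of one variable let $h_\Psi(X,Y)=(\Psi(X)-Y,\,X)$.

\begin{lemma}\label{l:henon}
Suppose that a metric has a hyperbolic closed geodesic $\gamma_1$ with a homoclinic band. Let $\Psi\in C_c^\infty(\R)$ and let $Z\subset\R^2$ be a compact disc. Then there is an arbitrarily small perturbation for which some return map, written in coordinates with constant Jacobian, is defined on $Z$ and arbitrarily $C^r$-close to $h_\Psi$.
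\end{lemma}

\begin{proof}
Take a geodesic in the band. Choose a point on it which is not on $\gamma_1$, is not a self-intersection, and near which the band foliates the surface. This is possible since the tails of the geodesic converge to $\gamma_1$. Let $Q$ be a small Fermi box around this point.

Let $\mathcal P$ be the square of the return map of $\gamma_1$. By the symplectic Sternberg theorem \cite{BLW}, there are smooth symplectic coordinates in which
$$
 \mathcal P(x,y)=\bigl(x\,\lambda(xy),\ y/\lambda(xy)\bigr),\qquad\lambda(0)>1 .
$$
Shrink the chart so that the trajectories defining $\mathcal P$ miss $Q$. Following the band gives a transition map $\mathcal T$ from a neighborhood of a point $(x^*,0)$ to a neighborhood of a point on the $y$-axis. Its trajectories cross $Q$ once. Since $\mathcal T$ preserves area and takes one axis to the other,
$$
 \mathcal T(x,y)=\bigl(-y/b'(x)+O(y^2),\ b(x)+O(y)\bigr)
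$$
for a smooth function $b$ with $b'\ne0$.

Let $\psi$ be any smooth function. Apply Lemma \ref{l:glue} in $Q$ to the geodesics starting on the curves $y=0$ and $y=\mu\psi(x)$. We get a smooth family of metrics, equal to the given one at $\mu=0$. The map $\mathcal P$ is unchanged, and $\mathcal T$ becomes $\mathcal T\circ\mathcal K_\mu$. Here $\mathcal K_0=\mathrm{id}$. In a neighborhood of $x^*$ which does not depend on $\psi$, the map $\mathcal K_\mu$ takes the first curve to the second. Hence
$$
 \mathcal K_\mu(x,y)=\bigl(x+O(\mu),\ y+\mu\psi(x)+O(\mu^2+|\mu y|)\bigr).
$$
Put $\mu=\lambda(0)^{-j}$ and $y=\mu\tilde y$. For $xy=O(\mu)$ we have $\lambda(xy)^j=\mu^{-1}(1+O(j\mu))$. So as $j\to\infty$, the return map $\mathcal P^j\circ\mathcal T\circ\mathcal K_\mu$ converges in $C^r$, near the point $(x^*,b(x^*))$, to
$$
 (x,\tilde y)\mapsto\Bigl(-\frac{\tilde y+\psi(x)}{b'(x)},\ b(x)\Bigr).
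$$
Now let $x=x^*+\ep X$ and $\tilde y=b(x^*)+\ep b'(x^*)Y$, and choose
$$
 \psi(x)=-b(x^*)-b'(x)\bigl(x^*+\ep\Psi(X)\bigr).
$$
The limit map becomes
$$
 (X,Y)\mapsto\Bigl(\Psi(X)-\frac{b'(x^*)}{b'(x)}Y,\ \frac{b(x)-b(x^*)}{\ep b'(x^*)}\Bigr),
$$
which tends to $h_\Psi$ in $C^r(Z)$ as $\ep\to0$. Choose $\ep$ small and then $j$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $\Phi$ and $r$ from Proposition \ref{p:disc}. A theorem of Turaev \cite{Tu} says that every smooth symplectic embedding of a disc into the plane can be $C^r$-approximated on compact subsets by compositions $h_{\Psi_N}\circ\dots\circ h_{\Psi_1}$ with polynomials $\Psi_i$. Apply it to $\Phi$, which extends to a slightly larger disc.

One function suffices to encode such a composition. Choose numbers $c_i$, $i\in\Z/N\Z$, far apart from one another. Choose $\Psi\in C_c^\infty(\R)$ with
$$
 \Psi(c_i+X)=\Psi_i(X)+c_{i+1}+c_{i-1}
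$$
for $X$ in a large interval. In coordinates centered at $(c_i,c_{i-1})$ and $(c_{i+1},c_i)$, the map $h_\Psi$ equals $h_{\Psi_i}$. So on a translate of $\mathbb D$ the iterate $h_\Psi^N$ is our composition.

By Lemmas \ref{l:band} and \ref{l:henon}, arbitrarily close to $g$ there is a conformal metric $\tilde g$ with a return map on a disc which, in coordinates with constant Jacobian, lies in the open neighborhood of $\Phi$ given by Proposition \ref{p:disc}. The same is true for every metric sufficiently $C^{r+1}$-close to $\tilde g$.

For any such metric, the trajectories through the invariant disc form a relatively compact open invariant subset of $U$. The return times are bounded, and the Liouville measure is the product of the area on the section and time. So this set is chaotic, and we can take $r_0=r+1$.
\end{proof}

\section{Proofs of Theorems \ref{t:generic} and \ref{t:spheres}}

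\begin{proof}[Proof of Theorem \ref{t:generic}]
By Theorem \ref{t:main}, every metric with a non-hyperbolic closed geodesic lies in the closure of $\mathcal E$. Ballmann, Thorbergsson and Ziller \cite{BTZ} proved that every $\frac14$-pinched metric on a sphere has such a geodesic. This gives (1).

Contreras and Mazzucchelli \cite{CM} proved that, on a closed surface, the metrics which are Anosov or have an elliptic closed geodesic are $C^2$-dense. Anosov metrics form an open set and have positive entropy, so they belong to $\mathcal E$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spheres}]
Away from the circle of fixed points, an $O(n-1)$-invariant metric is a warped product $\bar g+w^2g_{S^{n-2}}$ over a two-dimensional base. For the round metric the base is an open hemisphere and $w$ is the height. Consider unit speed geodesics whose angular momentum has norm $c$. In the region $w>c$ they project to reparametrized geodesics of the Jacobi metric
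$$
 \bar g_c=(1-c^2/w^2)\,\bar g .
$$

For the round metric take the great circle $t\mapsto2^{-1/2}(e^{it},e^{it},0)$. It has $c=\frac12$ and $w=2^{-1/2}>c$, so it projects to a closed geodesic of $\bar g_{1/2}$. The return map of this geodesic is the identity, because all great circles are closed.

Apply Theorem \ref{t:main} to $\bar g_{1/2}$ and this geodesic. Multiply $\bar g$ by the resulting conformal factor, and keep $w$. The factor equals $1$ outside a compact subset of the base. So we get a smooth invariant metric on $S^n$, as close to the round one as we wish.

For every invariant metric near this one and every $c$ near $\frac12$, the Jacobi metric has a chaotic set in a fixed compact part of the region $w>c$. The reduced flow is a smooth factor of the geodesic flow of $S^n$. By Fubini's theorem in $c$, the top exponent of the latter is positive on a set of positive Liouville measure. Pesin's formula gives positive entropy.

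Finally, real-analytic invariant metrics are dense among invariant metrics: approximate by a real-analytic metric and average over the group.
\end{proof}

We end with the local generation of entropy announced in the introduction.

\begin{corollary}\label{c:local}
For a residual set of metrics on a closed surface, every neighborhood of the orbit of every elliptic closed geodesic contains a chaotic set.
\end{corollary}

\begin{proof}
An elliptic closed geodesic has a locally unique continuation $\gamma_g$, which stays elliptic for $g$ in an open set $\mathcal U$ of metrics. Countably many such branches contain all elliptic closed geodesics of all metrics. Fix a branch and $j\in\mathbb N$. By Theorem \ref{t:main}, the metrics $g\in\mathcal U$ having no chaotic set in the $1/j$-neighborhood of the orbit of $\gamma_g$ form a nowhere dense set. Remove the union of these sets over all branches and all $j$.
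\end{proof}

\end{document}
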